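\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[totalwidth=14cm,totalheight=21cm]{geometry}

\newtheorem{defi}{Definition}[section]
\newtheorem{teo}[defi]{Theorem}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{oss}[defi]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Tt}{\mathbb{T}}
\newcommand{\Hit}{\mathrm{Hit}_{n}}
\newcommand{\Mod}{\mathrm{Mod}(S)}
\newcommand{\Syst}{\mathrm{Syst}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\fa}{\mathfrak{a}}

\title[Critical exponent of Hitchin representations]{Degeneration of the critical exponent of Hitchin representations}
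\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Using the parameterisation of the $\PSL(n,\R)$-Hitchin component by holomorphic differentials, we prove that for every $n\geq 3$ the critical exponent is asymptotic to $c/t$, with $c>0$, along almost every ray. We also show that this order of decay is typical for the Goldman volume, and that the mapping class group acts properly discontinuously on a dense open subset of the Weyl chamber length boundary.
\end{abstract}

{\let\thefootnote\relax\footnotetext{Mathematics Subject Classification: 57K20, 22E40, 53C07, 32G15.}}

\section*{Introduction}
Let $S$ be a closed oriented surface of genus $g\geq 2$, with fundamental group $\Gamma$. Hitchin (\cite{Hit92}) found a component $\Hit$ of the space of representations of $\Gamma$ into $\PSL(n,\R)$ which is a cell of dimension $N=(n^{2}-1)(2g-2)$, and which is Teichm\"uller space for $n=2$. By work of Labourie (\cite{Lab06}), every $\rho\in\Hit$ assigns to each closed curve $\gamma$ a positive Hilbert length $\ell_{\rho}(\gamma)$, the logarithm of the ratio of the extreme eigenvalues of $\rho(\gamma)$. The exponential growth rate of these lengths is the critical exponent, or entropy, $\delta(\rho)$. It equals $1$ on Teichm\"uller space, but in higher rank it can degenerate. It tends to $0$ along rays of cubic differentials for $n=3$ (Nie, \cite{Nie}), and along the internal sequences of Zhang (\cite{Zha}) for all $n\geq 3$. In anti-de Sitter geometry, Tamburelli (\cite{Tam}) proved that the Lorentzian Hausdorff dimension of the limit set, which is the analogous exponent (\cite{GM}), tends to $0$ along every ray of quadratic differentials.

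These families are special, and $\delta$ is constant along other diverging families, such as the Fuchsian locus or an orbit of the mapping class group $\Mod$. Burger, Iozzi, Parreau and Pozzetti (\cite{BIPP}) isolated the set $\Omega$ of points of positive systole in the Weyl chamber length boundary $\partial\Hit$. They showed that $\Omega$ is open, that it is non-empty for $n\geq 3$, that $\Mod$ acts properly discontinuously on it, and that $\delta$ tends to $0$ along sequences converging to it. This leaves open whether such degenerations are the exception or the rule.

\medskip
We prove that they are the rule, in three senses. Fix a complex structure on $S$, with canonical bundle $K$. Hitchin's parameterisation associates a representation $\rho_{q}$ to every $q=(q_{2},\dots,q_{n})\in\bigoplus_{j=2}^{n}H^{0}(K^{j})$, and the ray through $q$ is $t\cdot q=(t^{j}q_{j})_{j}$. We call $q$ \emph{non-resonant} if its spectral curve is smooth and the real part of the tautological form has non-zero period on every integral homology class that is not pulled back from $S$. This excludes a countable union of real-analytic hypersurfaces. Let $\ell_{0}$ be the length function of a fixed hyperbolic metric.

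\medskip\noindent
{\bf Theorem \ref{thm:rays}.} {\it Let $n\geq 3$ and let $q$ be non-resonant. Then $t\,\delta(\rho_{t\cdot q})$ converges to a positive real number as $t\to+\infty$. Moreover, there is $C>0$ such that
\[
C^{-1}t\,\ell_{0}(\gamma)\leq \ell_{\rho_{t\cdot p}}(\gamma)\leq Ct\,\ell_{0}(\gamma)
\]
for all $\gamma\in\Gamma$, all $t\geq C$ and all $p$ in a neighbourhood of $q$.}

\medskip
Thus the critical exponent has order $1/t$ for an open set of directions of full measure. The growth of the holonomy along rays (\cite{KNPS}) has been computed along non-critical paths in \cite{CL} and \cite{Moc16}, and along all closed curves for cubic differentials in $\PSL(3,\R)$ (\cite{LTW}) and quartic differentials in $\mathrm{PSp}(4,\R)$ (\cite{Ma}). To control the critical exponent one needs a lower bound valid for all curves at once. We obtain it without computing any length, from the following inequality. Here $\|\rho\|$ is the total Hilbert length of a fixed filling system of curves.

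\medskip\noindent
{\bf Proposition \ref{prop:asym}.} {\it There is $C>0$ such that, for every $\rho\in\Hit$ and every commutator $\gamma\in\Gamma$, the extreme eigenvalues of $\rho(\gamma)$ satisfy
\[
\big|\log|\lambda_{1}\lambda_{n}|\big|\leq C\inf_{f\in\Mod}\|f\cdot\rho\| \ .
\]}

\noindent
It implies that every degeneration of zero systole satisfies one of countably many linear equations in the lengths of simple curves. This also gives a statement about Goldman's symplectic volume, in which no complex structure appears. Let $B_{t}=\{\rho\in\Hit : \|\rho\|\leq t\}$.

\medskip\noindent
{\bf Theorem \ref{thm:volume}.} {\it Let $n\geq 3$. For large $t$ the volume of $B_{t}$ is comparable to $t^{N}$. For every $\epsilon>0$ there is $C>0$ such that, for $t\geq C$, all $\rho\in B_{t}$ outside a set of volume at most $\epsilon t^{N}$ satisfy $C^{-1}t\,\ell_{0}\leq\ell_{\rho}\leq Ct\,\ell_{0}$, hence $(Ct)^{-1}\leq\delta(\rho)\leq Ct^{-1}$.}

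\medskip
The quotient $\Hit/\Mod$ (\cite{CJ}) and its thick part (\cite{An}) are known to have infinite volume for $n\geq 3$. Corollary \ref{cor:moduli} shows that this volume grows exactly like $t^{N}$.

Finally, by estimating lengths along generalised twist deformations, we prove that every degeneration can be perturbed into one of positive systole.

\medskip\noindent
{\bf Theorem \ref{thm:dense}.} {\it For $n\geq 3$ the set $\Omega$ is dense in $\partial\Hit$. In particular, $\Mod$ acts properly discontinuously on a dense open subset of $\partial\Hit$.}

\medskip
In contrast, for $n=2$ the set $\Omega$ is empty and the action on Thurston's boundary is minimal (\cite{FLP}).

Theorem \ref{thm:rays} cannot hold for all rays, since some are Fuchsian. We do not determine which resonant rays are exceptional, and we have no formula for the limit of $t\,\delta$ in terms of the spectral curve.

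\subsection*{Outline of the paper} Section \ref{sec:back} collects the results we use on currents, Hitchin representations and Higgs bundles. In Section \ref{sec:syst} we give a criterion for positive systole and apply it to the volume. Rays are treated in Section \ref{sec:rays}, and the density of $\Omega$ in Section \ref{sec:dense}.

\section{Background}\label{sec:back}
In this section we fix the notation and state the known results we rely on. All closed curves are homotopically non-trivial.

\subsection{Geodesic currents}
A geodesic current is a $\Gamma$-invariant Radon measure on the space of unoriented geodesics of $\tilde S$. The intersection number $i$ of closed curves extends continuously and bilinearly to currents, and measured laminations are the currents with $i(\nu,\nu)=0$ (\cite{Bon}). A current $\mu$ is \emph{filling} if $i(\mu,\nu)>0$ for all $\nu\neq 0$. In this case $\{\nu : i(\mu,\nu)\leq 1\}$ is compact.

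We fix non-separating simple closed geodesics $\beta_{1},\dots,\beta_{d}$ that cut $S$ into discs. Their sum is filling, and we put $\|\nu\|=\sum_{j}i(\nu,\beta_{j})$. By compactness, the $\nu$-mass of a given compact set, and the intersection of $\nu$ with a given curve, are bounded by a constant times $\|\nu\|$. A current is determined by its intersections with closed curves (\cite{Otal}), so a sequence of currents converges if and only if these numbers do. We set
\[
\Syst(\nu)=\inf_{\gamma}i(\nu,\gamma), \qquad \delta(\nu)=\limsup_{R\to+\infty}\frac{1}{R}\log\#\{\gamma : i(\nu,\gamma)\leq R\} \ ,
\]
where $\gamma$ ranges over closed geodesics. A measured lamination is \emph{arational} if it has positive intersection with every simple closed curve. It is then minimal and has no atoms.

\begin{teo}[Theorems 1.2, 1.3, 1.7 and Corollary 1.5 \cite{BIPP}]\label{thm:BIPP}
The systole is continuous, and it is positive exactly on the filling currents. A current that has positive intersection with every simple closed curve is either filling or an arational lamination.
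\end{teo}

The next facts are standard.

\begin{lemma}\label{lm:currents}
{\rm (1)} For every compact set of filling currents there is $C>0$ such that $C^{-1}\ell_{0}\leq i(\nu,\cdot)\leq C\ell_{0}$ for all $\nu$ in the set. The function $\delta$ is finite, positive and continuous on filling currents.

{\rm (2)} If $\nu$ is an arational lamination, then $\inf_{f\in\Mod}\|f\cdot\nu\|=0$.
\end{lemma}
\begin{proof}
(1) The currents $\gamma/\ell_{0}(\gamma)$ lie in a compact set of non-zero currents, and $i$ is continuous. This gives the inequalities. It also shows that $i(\nu_{j},\gamma)/i(\nu,\gamma)\to 1$ uniformly in $\gamma$ when $\nu_{j}$ converges to a filling current $\nu$.

(2) Take a transverse arc of positive measure less than $\epsilon$. By minimality it cuts the leaves into segments, which form finitely many parallel families. Keeping one segment in each family and collapsing the arc, we obtain a graph with one vertex. Each of its loops has intersection at most $\epsilon$ with $\nu$. A closed curve disjoint from the graph has zero intersection with $\nu$, so the complementary regions are discs. Hence $2g$ of the loops cut $S$ into a single disc. There are finitely many such systems of loops up to $\Mod$. So for some $f$ the curves $f^{-1}(\beta_{j})$ are words in these loops of length bounded independently of $\epsilon$, and $\|f\cdot\nu\|\leq C\epsilon$.
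\end{proof}

\subsection{Hitchin representations}
We lift Hitchin representations continuously to $\SL(n,\R)$. For $\gamma\neq 1$, the eigenvalues of $\rho(\gamma)$ are real, have the same sign, and satisfy $|\lambda_{1}|>\dots>|\lambda_{n}|$. We put
\[
\omega_{k}^{\rho}(\gamma)=\log|\lambda_{1}\cdots\lambda_{k}| \quad (1\leq k\leq n-1), \qquad \ell_{\rho}(\gamma)=\omega^{\rho}_{1}(\gamma)+\omega^{\rho}_{1}(\gamma^{-1}) \ .
\]
Notice that $\omega^{\rho}_{1}(\gamma^{-1})=\omega^{\rho}_{n-1}(\gamma)$ and $0\leq\omega^{\rho}_{k}\leq n\ell_{\rho}$. There is a continuous equivariant map $\xi=(\xi^{1},\dots,\xi^{n-1})$ from $\partial\Gamma$ to the space of complete flags, which sends distinct points to transverse flags and attracting fixed points to attracting flags (\cite{Lab06}).

For $x\in\partial\Gamma$, let $e_{x}$ span $\xi^{1}(x)$ and let $e_{x}^{*}$ be a linear form with kernel $\xi^{n-1}(x)$. Put $G(x,y)=\log|e_{x}^{*}(e_{y})|$ for $x\neq y$. For cyclically ordered $x,x',y,y'$, the cross-ratio
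\[
b(x,x';y,y')=G(x,y)+G(x',y')-G(x,y')-G(x',y)
\]
is positive (\cite{Lab07}). The formula
\begin{equation}\label{eq:box}
2\nu_{\rho}([x,x']\times[y,y'])=b(x,x';y,y')+b(y,y';x,x')
\end{equation}
defines a current with $i(\nu_{\rho},\gamma)=\ell_{\rho}(\gamma)$ (\cite{MZ}). We write $\|\rho\|=\|\nu_{\rho}\|$ and $\delta(\rho)=\delta(\nu_{\rho})$.

Let $L_{\rho}=(\omega^{\rho}_{1},\dots,\omega^{\rho}_{n-1}):\Gamma\to\R^{n-1}$. A \emph{limit length function} is a pointwise limit $L$ of functions $L_{\rho_{j}}/t_{j}$ with $t_{j}\to+\infty$. It has an associated current $\nu_{L}=\lim\nu_{\rho_{j}}/t_{j}$. If $\|\rho_{j}\|/t_{j}$ is bounded, such a limit exists along a subsequence. The boundary $\partial\Hit$ is the set of projective classes of non-zero limit length functions (\cite{Par}), and $\Omega$ is the subset where $\nu_{L}$ is filling.

We denote by $\vol$ the Liouville measure of Goldman's symplectic form. It is invariant under $\Mod$.

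\begin{lemma}\label{lm:slab}
Let $\gamma$ be a simple closed curve and let $H(\rho)$ be a non-trivial linear combination of the $\omega_{k}^{\rho}(\gamma)$. There are constants $C, C_{H}$ such that, for $t\geq 1$ and $h>0$,
\[
\vol(B_{t})\leq Ct^{N}, \qquad \vol\{\rho\in B_{t} : |H(\rho)|\leq h\}\leq C_{H}\,h\,t^{N-1} \ .
\]
\end{lemma}
\begin{proof}
Choose a pants decomposition containing $\gamma$. The associated Bonahon--Dreyer coordinates identify $\Hit$ with an open convex cone in $\R^{N}$ (\cite{BD}). In them $L_{\rho}(\gamma)$ is a linear function whose image is open (\cite{BD}, \cite{Zha}), so $H$ is a non-zero linear form. Moreover, $\vol$ is a constant multiple of Lebesgue measure. Indeed, Goldman's form has constant coefficients after adding to the gluing parameters suitable functions of the other coordinates (\cite{SWZ}, \cite{SZ}).

It remains to see that $B_{t}$ lies in a ball of radius $O(t)$. Finitely many traces embed $\Hit$ as a closed semi-algebraic subset of a Euclidean space, and these traces are at most $e^{Ct}$ in absolute value on $B_{t}$. The coordinates are logarithms of triple and double ratios of eigenflags of fixed elements of $\Gamma$. These ratios and their inverses are continuous semi-algebraic functions, so they are bounded by polynomials in the traces (\cite[Proposition 2.6.2]{BCR}).
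\end{proof}

\subsection{A parameterisation using Higgs bundles}\label{subsec:higgs}
Fix a complex structure on $S$ and a square root of $K$. The spectral curve $\pi:\Sigma_{q}\to S$ of $q$ is the curve $\tau^{n}+q_{2}\tau^{n-2}+\dots+q_{n}=0$ in the total space of $K$, where $\tau$ is the tautological $1$-form. It is smooth for $q$ outside a proper algebraic subset, and we assume this from now on.

The quotient $\Lambda$ of $H_{1}(\Sigma_{q},\Z)$ by the image of the transfer from $H_{1}(S,\Z)$ is a lattice of rank $N$. The $\SL(n,\C)$-Higgs bundles with spectral curve $\Sigma_{q}$ are the direct images of $(\mathcal{L}\otimes\pi^{*}K^{(n-1)/2},\tau)$, with $\mathcal{L}$ in the Prym variety (\cite{BNR}). We regard $\mathcal{L}$ as a flat unitary connection $d+iy$, with $y$ in the torus $\Tt=\Hom(\Lambda,\R/2\pi\Z)$. The non-abelian Hodge correspondence turns each of these Higgs bundles into a representation into $\SL(n,\C)$, and $y=0$ gives $\rho_{q}$ (\cite{Hit92}). Define $x(q)\in\Hom(\Lambda,\R)$ by
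\[
\langle a,x(q)\rangle=2\,\Re\int_{a}\tau \ .
\]
The variation of $\tau$ identifies the variations of $q$ with the holomorphic $1$-forms on $\Sigma_{q}$ of zero trace. Hence $x$ is a local diffeomorphism, and $x(t\cdot q)=t\,x(q)$.

\begin{defi}
A point $q$ is non-resonant if $\Sigma_{q}$ is smooth and $\langle a,x(q)\rangle\neq 0$ for every $a\in\Lambda\setminus\{0\}$.
\end{defi}

Choose Euclidean coordinates $x=(s,x')$ on $\Hom(\Lambda,\R)$ with $x(q)=(1,0)$. For small $r>0$, the cone $\mathcal{C}=\{s>0,\ |x'|\leq rs\}$ parameterises a neighbourhood of the ray through $q$, and $\mathcal{C}\times\Tt$ parameterises the Higgs bundles above it. The norm of the Higgs field in the harmonic metric is at most a constant times one plus the maximum of its eigenvalues (\cite[Section 2.1]{Moc16}). The flat connection is the sum of a unitary connection, the Higgs field and its adjoint. So for every $\gamma$ there is $A$ such that
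\begin{equation}\label{eq:growth}
|\tr\,\rho(\gamma)|\leq e^{As} \quad \text{on } \ \mathcal{C}\times\Tt, \ \text{ for } s\geq 1 \ .
\end{equation}

The moduli space carries Hitchin's hyperk\"ahler metric $g_{H}$. Let $I$ be the complex structure of Higgs bundles, with holomorphic symplectic form $\Theta$. Let $J$ be the complex structure of the character variety, for which traces are holomorphic. It is obtained from $g_{H}$ and $\Theta$ by linear algebra. The Hitchin component is an $I$-complex submanifold, whose K\"ahler form is a constant multiple of Goldman's form.

On $\mathcal{C}\times\Tt$ there is also the semi-flat hyperk\"ahler metric $g_{sf}$, with the same $I$ and $\Theta$ (\cite{Freed}, \cite[Section 1.1]{Moc23}). Represent a tangent vector $(\dot x,\dot y)$ by harmonic forms on the spectral curve, and identify it with $(\dot x^{1,0},i\dot y^{0,1})$. Then $I$ is multiplication by $i$, the form $\Theta$ is given by Serre duality, and $g_{sf}$ is the $L^{2}$ metric. These are the formulas for Higgs line bundles on the spectral curve, whose flat connections are $d+x+iy$. Therefore
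\[
w=x+iy
\]
is holomorphic for the complex structure $J_{sf}$ obtained from $g_{sf}$ and $\Theta$. The coefficients of $I$, $\Theta$ and $g_{sf}$ in the coordinates $(x,y)$ are independent of $y$ and homogeneous of degree $0$ in $x$. In particular, $g_{sf}$ is uniformly equivalent to the Euclidean metric.

\begin{teo}[\cite{Moc23}]\label{thm:moc}
There is $\epsilon>0$ such that $g_{H}-g_{sf}=O(e^{-\epsilon s})$ as $s\to+\infty$, uniformly on $\mathcal{C}\times\Tt$.
\end{teo}

This is proved in \cite{Moc23} for $\mathrm{GL}(n,\C)$, uniformly along the rays through any compact set of Higgs bundles with smooth spectral curve. We have restricted it to trivial determinant and traceless Higgs field. Together with (\ref{eq:growth}), it gives:

\begin{cor}\label{cor:fat}
For every sufficiently small neighbourhood $V$ of $q$ there is $C>0$ such that, for large $t$, the set $\{\rho_{t\cdot p} : p\in V\}$ is contained in $B_{Ct}$ and has volume at least $t^{N}/C$.
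\end{cor}

\section{Systole}\label{sec:syst}
In this section we find a sufficient condition for a limit length function to have positive systole, and we show that it is typically satisfied.

\subsection{Asymmetry of the length spectrum}
Put
\[
\varphi_{\rho}(\gamma)=\omega_{1}^{\rho}(\gamma)-\omega_{1}^{\rho}(\gamma^{-1})=\log|\lambda_{1}\lambda_{n}| \ .
\]
We show that $\varphi_{\rho}$ is a quasimorphism whose defect is controlled by $\nu_{\rho}$. The link between the two is the triple ratio of three flags (\cite{FG}).

\begin{prop}\label{prop:asym}
There is $C>0$ such that $|\varphi_{\rho}(\gamma)|\leq C\inf_{f\in\Mod}\|f\cdot\rho\|$ for every $\rho\in\Hit$ and every commutator $\gamma\in\Gamma$.
\end{prop}
\begin{proof}
The set of commutators is invariant under automorphisms, so it is enough to prove the bound with $\|\rho\|$ on the right. All constants below are independent of $\rho$. For distinct $x,y,z\in\partial\Gamma$, let
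\[
c(x,y,z)=G(x,y)+G(y,z)+G(z,x)-G(y,x)-G(z,y)-G(x,z) \ ,
\]
and let $c=0$ on the other triples. This function does not depend on the choice of the $e_{x}$ and $e_{x}^{*}$. It is alternating and $\Gamma$-invariant. If $x,x',y,z$ are cyclically ordered, then
\[
c(x,y,z)-c(x',y,z)=b(x,x';y,z)-b(y,z;x,x') \ .
\]
Both cross-ratios are positive, so by (\ref{eq:box})
\begin{equation}\label{eq:osc}
|c(x,y,z)-c(x',y,z)|\leq 2\nu_{\rho}([x,x']\times[y,z]) \ .
\end{equation}

The space of positively oriented triples is connected, and $\Gamma$ acts cocompactly on it. We can thus choose finitely many products of three disjoint closed intervals, with connected union, whose translates cover this space. Moving one point at a time, (\ref{eq:osc}) bounds the oscillation of $c$ on each product by a constant times the mass of a fixed compact set of geodesics. Hence there is $\kappa=\kappa(\rho)\in\R$ such that
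\begin{equation}\label{eq:kappa}
|c-\kappa\,\mathrm{or}|\leq C\|\rho\| \ ,
\end{equation}
where $\mathrm{or}\in\{0,\pm 1\}$ is the orientation of a triple.

Fix $x\in\partial\Gamma$ with trivial stabiliser. Define $\psi(1)=0$ and, for $\gamma\neq 1$,
\[
\psi(\gamma)=\log|e_{x}^{*}(\rho(\gamma)e_{x})|-\log|e_{x}^{*}(\rho(\gamma)^{-1}e_{x})| \ .
\]
Choosing the vectors and linear forms equivariantly along the orbit of $x$, we find
\[
\psi(\alpha)+\psi(\beta)-\psi(\alpha\beta)=c(x,\alpha x,\alpha\beta x) \ .
\]
So the group cocycle on the right vanishes on every $2$-cycle. On the other hand, $\mathrm{or}(x,\alpha x,\alpha\beta x)$ represents a non-zero multiple of the Euler class of $S$. Evaluating (\ref{eq:kappa}) on a fixed cycle representing the fundamental class gives $|\kappa|\leq C\|\rho\|$. Therefore $|c|\leq C\|\rho\|$, and $\psi$ is a quasimorphism of defect at most $C\|\rho\|$.

For $\gamma\neq 1$, the flag $\xi(x)$ is transverse to the attracting and repelling flags of $\rho(\gamma)$. Hence $\psi(\gamma^{j})/j\to\varphi_{\rho}(\gamma)$, that is, $\varphi_{\rho}$ is the homogenisation of $\psi$. Its defect is at most twice that of $\psi$, and a homogeneous quasimorphism is bounded on commutators by its defect (\cite[Section 2.2 and Lemma 2.58]{Cal}).
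\end{proof}

Fix a simple closed curve $\gamma_{0}$ bounding a one-holed torus, so that $\gamma_{0}$ is a commutator. Let $\mathcal{H}$ be the countable family of functions
\[
\rho\mapsto\ell_{\rho}(\gamma) \quad (\gamma \text{ simple}), \qquad \rho\mapsto\varphi_{\rho}(\gamma_{0}) \ .
\]
Each $H\in\mathcal{H}$ is linear in $L_{\rho}$, so $H(L)$ makes sense for a limit length function $L$. For $n\geq 3$ the combination $\varphi_{\rho}=\omega^{\rho}_{1}-\omega^{\rho}_{n-1}$ is non-trivial, so Lemma \ref{lm:slab} applies to every $H\in\mathcal{H}$.

\begin{cor}\label{cor:criterion}
Let $L$ be a limit length function with $H(L)\neq 0$ for all $H\in\mathcal{H}$. Then $\nu_{L}$ is filling.
\end{cor}
\begin{proof}
Otherwise $\nu_{L}$ is arational, by Theorem \ref{thm:BIPP}. Passing to the limit in Proposition \ref{prop:asym}, we get $|\varphi_{L}(\gamma_{0})|\leq C\|f\cdot\nu_{L}\|$ for every $f\in\Mod$. By Lemma \ref{lm:currents}(2), $\varphi_{L}(\gamma_{0})=0$, a contradiction.
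\end{proof}

\subsection{Typical representations}

\begin{teo}\label{thm:volume}
Let $n\geq 3$. For large $t$ the volume of $B_{t}$ is comparable to $t^{N}$. For every $\epsilon>0$ there is $C>0$ such that, for $t\geq C$, all $\rho\in B_{t}$ outside a set of volume at most $\epsilon t^{N}$ satisfy
\begin{equation}\label{eq:bilip}
C^{-1}t\,\ell_{0}\leq\ell_{\rho}\leq Ct\,\ell_{0} \ ,
\end{equation}
hence $(Ct)^{-1}\leq\delta(\rho)\leq Ct^{-1}$.
\end{teo}
\begin{proof}
The first claim follows from Lemma \ref{lm:slab} and Corollary \ref{cor:fat}. Choose numbers $\eta_{H}>0$ with $\sum_{H\in\mathcal{H}}C_{H}\eta_{H}\leq\epsilon$, and let
\[
B_{t}'=\{\rho\in B_{t} : |H(\rho)|\geq\eta_{H}t \ \text{ for all } H\in\mathcal{H}\} \ .
\]
By Lemma \ref{lm:slab}, $\vol(B_{t}\setminus B'_{t})\leq\epsilon t^{N}$.

We claim that there is $\eta>0$ such that $\Syst(\nu_{\rho})\geq\eta t$ for all large $t$ and all $\rho\in B'_{t}$. If not, there are $t_{j}\to+\infty$ and $\rho_{j}\in B'_{t_{j}}$ with $\Syst(\nu_{\rho_{j}}/t_{j})\to 0$. A subsequence of $L_{\rho_{j}}/t_{j}$ converges to some $L$ with $|H(L)|\geq\eta_{H}$ for all $H$. Then $\nu_{L}$ is filling by Corollary \ref{cor:criterion}, which contradicts the continuity of the systole.

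The currents $\nu_{\rho}/t$ therefore lie in the compact set $\{\|\nu\|\leq 1,\ \Syst(\nu)\geq\eta\}$, and (\ref{eq:bilip}) follows from Lemma \ref{lm:currents}(1). The bounds on $\delta$ follow because $\ell_{0}$ has critical exponent $1$.
\end{proof}

\begin{cor}\label{cor:moduli}
Let $n\geq 3$. For large $t$, the image of $B_{t}$ in $\Hit/\Mod$ has volume comparable to $t^{N}$. For a suitable $\eta>0$, the same holds for the part of this image where the systole is at least $\eta t$.
\end{cor}
\begin{proof}
The upper bound is clear. For small $\epsilon$, the representations in $B_{t}$ satisfying (\ref{eq:bilip}) form a set of volume comparable to $t^{N}$. If $\rho$ and $f\cdot\rho$ both belong to it, then $f$ distorts $\ell_{0}$ by a factor at most $C^{2}$. So $f$ lies in a finite set independent of $t$, and the projection to the quotient has bounded multiplicity on this set.
\end{proof}

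\section{Critical exponents}\label{sec:rays}
In this section we study the critical exponent along a ray. A single ray has measure zero, so Theorem \ref{thm:volume} does not apply directly. We show that near a non-resonant ray each $H\in\mathcal{H}$ is, up to a bounded error, an integral linear function of the periods. If it vanished to first order along the ray, it would be bounded on a set of large volume.

\subsection{Holomorphic coordinates near a ray}
We keep the notation of Section \ref{subsec:higgs}. Holomorphic coordinates asymptotic to $w$ are part of the picture proposed by Gaiotto, Moore and Neitzke (\cite{GMN}). We only need a weak form of it, which follows from Theorem \ref{thm:moc} and H\"ormander's estimate.

\begin{lemma}\label{lm:coordinates}
After shrinking $r$, there are $R_{1},R_{2},\eta>0$ and an injective $J$-holomorphic map
\[
W:\{|x'|<rs/2,\ s>R_{1}\}\times\Tt\longrightarrow\Hom(\Lambda,\C/2\pi i\Z)
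\]
such that $W=w+O(e^{-\eta s/2})$. Its image contains every point whose real part lies in $\mathcal{C}'=\{|x'|<rs/3,\ s>R_{2}\}$.
\end{lemma}
\begin{proof}
We first estimate $J$. On the universal cover of $\mathcal{C}\times\Tt$, the structure $I$ is invariant under dilations and under translations in $y$. So, in a slightly smaller cone and for large $s$, unit balls carry $I$-holomorphic charts with uniform bounds. In these charts $g_{H}$ is a Ricci-flat K\"ahler metric, uniformly equivalent to the Euclidean one. By the interior estimates for such metrics (\cite{SW}), all its derivatives are uniformly bounded. We interpolate between these bounds and Theorem \ref{thm:moc}. After shrinking $r$ and $\epsilon$, the tensor $J-J_{sf}$ and its derivatives up to order three are $O(e^{-\epsilon s})$.

Fix $\eta>0$ with $\eta(1+r)<\epsilon$. For large $R$, let
\[
\chi(x)=\sqrt{R^{2}+|x'|^{2}}-rs+\frac{1}{s}, \qquad D=\{s>0,\ \chi<0\}\times\Tt \ .
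\]
On $D$ we have $s>R/r$, $|x'|<rs$ and $-rs<\chi<0$. The first two derivatives of $\chi$ are bounded, and its real Hessian is at least $cs^{-3}$, with constants independent of $R$. For $J_{sf}$, the complex Hessian of a function of $x$ is a constant multiple of its real Hessian. Replacing $J_{sf}$ by $J$ changes it by $O(e^{-\epsilon s})$ times the size of the first two derivatives. Hence, if $R$ is large, the $J$-complex Hessians of $\chi$, $|x|^{2}$ and $\phi=\eta(\chi-s)$ are at least $c's^{-3}$ on $D$. In particular, $|x|^{2}-\log(-\chi)$ is a plurisubharmonic exhaustion of $D$.

Thus $(D,J,g_{H})$ is a weakly pseudoconvex K\"ahler manifold with a parallel holomorphic volume form. For $a$ in a basis of $\Lambda$, the form $\bar\partial\langle a,w\rangle$ is well defined on $D$ and $\bar\partial$-closed. It is $O(e^{-\epsilon s})$, and so are its first two derivatives. Since $\eta s\leq-\phi\leq\eta(1+r)s$,
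\[
\int_{D}s^{3}\,|\bar\partial\langle a,w\rangle|^{2}e^{-\phi}<+\infty \ .
\]
By H\"ormander's estimate (\cite[Theorem VIII.6.1]{Dem}), there is a function $h_{a}$ on $D$ with
\[
\bar\partial h_{a}=\bar\partial\langle a,w\rangle, \qquad \int_{D}|h_{a}|^{2}e^{\eta s}<+\infty \ .
\]
Elliptic estimates on unit balls give $|h_{a}|+|dh_{a}|=O(e^{-\eta s/2})$ at distance at least $1$ from $\partial D$.

The map $W$ defined by $\langle a,W\rangle=\langle a,w\rangle-h_{a}$ is holomorphic. For large $R_{1}$, its lift to the universal cover is defined on a convex set and differs from the identity by a periodic map of $C^{1}$ norm less than $1/2$. So $W$ is injective. By the contraction principle, its image contains the stated set if $R_{2}$ is large.
\end{proof}

\begin{prop}\label{prop:monomial}
Let $q$ be non-resonant and let $\gamma\in\Gamma$. There are $a_{\gamma}\in\Lambda$ and a neighbourhood $V$ of $q$ such that
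\[
\omega_{1}^{\rho_{t\cdot p}}(\gamma)=t\langle a_{\gamma},x(p)\rangle+O(1) \quad \text{as } t\to+\infty \ ,
\]
uniformly in $p\in V$.
\end{prop}
\begin{proof}
By Lemma \ref{lm:coordinates}, the trace of $\gamma$ is a holomorphic function of $W$ on the tube over $\mathcal{C}'$. It has a Laurent expansion
\[
\tr\,\rho(\gamma)=\sum_{a\in\Lambda}c_{a}e^{\langle a,W\rangle} \ ,
\]
which converges absolutely and locally uniformly. The set $P=\{a : c_{a}\neq 0\}$ is non-empty, because traces do not vanish on $\Hit$. By (\ref{eq:growth}) and Cauchy's inequalities, $|c_{a}|\leq Ce^{A|z|-\langle a,z\rangle}$ for all $z\in\mathcal{C}'$. Letting $z$ go to infinity along rays, we get $\langle a,z\rangle\leq A|z|$ for all $a\in P$ and all $z$ in the cone $\{|x'|<rs/3\}$.

Apply this to $z+\epsilon_{0}a/|a|$, with $z$ near $x(q)$ and $\epsilon_{0}>0$ small. We obtain
\[
\langle a,z\rangle\leq A'-\epsilon_{0}|a| \qquad \text{for all } a\in P \ .
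\]
So $a\mapsto\langle a,x(q)\rangle$ attains its maximum on $P$. Since $q$ is non-resonant, it does so at a single point $a_{\gamma}$. The same inequality shows that there are $\kappa>0$ and a compact neighbourhood $Z$ of $x(q)$ such that $\langle a,z\rangle\leq\langle a_{\gamma},z\rangle-\kappa$ for all $z\in Z$ and all other $a\in P$.

Choose $t_{0}$ with $t_{0}Z\subset\mathcal{C}'$. If $\Re W=tz$ with $z\in Z$ and $t\geq t_{0}$, then
\[
\sum_{a\neq a_{\gamma}}|c_{a}|e^{t\langle a,z\rangle}\leq e^{(t-t_{0})(\langle a_{\gamma},z\rangle-\kappa)}\sum_{a}|c_{a}|e^{t_{0}\langle a,z\rangle}\leq Ce^{t\langle a_{\gamma},z\rangle-\kappa t} \ .
\]
Hence $\log|\tr\,\rho(\gamma)|=\langle a_{\gamma},\Re W\rangle+O(1)$ for large $t$. At $\rho_{t\cdot p}$ we have $\Re W=t\,x(p)+o(1)$. Finally, $\log|\tr\,\rho(\gamma)|$ and $\omega_{1}^{\rho}(\gamma)$ differ by at most $\log n$ on $\Hit$, because the eigenvalues have the same sign.
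\end{proof}

\subsection{Asymptotics of the critical exponent}

\begin{teo}\label{thm:rays}
Let $n\geq 3$ and let $q$ be non-resonant. Then $\nu_{\rho_{t\cdot q}}/t$ converges to a filling current $\nu_{q}$, and
\[
\lim_{t\to+\infty}t\,\delta(\rho_{t\cdot q})=\delta(\nu_{q})\in(0,+\infty) \ .
\]
Moreover, there is $C>0$ such that $C^{-1}t\,\ell_{0}\leq\ell_{\rho_{t\cdot p}}\leq Ct\,\ell_{0}$ for all $t\geq C$ and all $p$ in a neighbourhood of $q$.
\end{teo}
\begin{proof}
By Proposition \ref{prop:monomial}, $\ell_{\rho_{t\cdot p}}(\gamma)/t$ converges for every $\gamma$ as $(t,p)\to(+\infty,q)$. So $\nu_{\rho_{t\cdot p}}/t$ converges to a current $\nu_{q}$. Let $L$ be a limit of $L_{\rho_{t\cdot q}}/t$ along a sequence, so that $\nu_{L}=\nu_{q}$.

Let $H\in\mathcal{H}$. It has the form $\omega_{1}(\gamma)\pm\omega_{1}(\gamma^{-1})$. By Proposition \ref{prop:monomial}, there are $a\in\Lambda$ and a neighbourhood $V$ of $q$ such that
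\[
H(\rho_{t\cdot p})=t\langle a,x(p)\rangle+O(1) \quad \text{for } p\in V \ .
\]
In particular $H(L)=\langle a,x(q)\rangle$. Suppose that $H(L)=0$. Then $a=0$ by non-resonance, so $H$ is bounded on $\{\rho_{t\cdot p} : p\in V\}$, uniformly for large $t$. By Corollary \ref{cor:fat}, this set lies in $B_{Ct}$ and has volume at least $t^{N}/C$. By Lemma \ref{lm:slab}, its volume is $O(t^{N-1})$. This contradiction shows that $H(L)\neq 0$.

Hence $\nu_{q}$ is filling, by Corollary \ref{cor:criterion}. Since $t\,\delta(\rho)=\delta(\nu_{\rho}/t)$, the limit follows from the continuity of $\delta$. By Theorem \ref{thm:BIPP}, $\nu_{q}$ has a compact neighbourhood consisting of filling currents. This neighbourhood contains $\nu_{\rho_{t\cdot p}}/t$ for large $t$ and $p$ near $q$, and Lemma \ref{lm:currents}(1) gives the last claim.
\end{proof}

\begin{oss}
The translation length of $\rho(\gamma)$ in the symmetric space is comparable to $\ell_{\rho}(\gamma)$, with constants depending only on $n$. So the exponential growth rate of the translation lengths also has order $1/t$ in Theorems \ref{thm:volume} and \ref{thm:rays}.
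\end{oss}

\section{Domain of discontinuity}\label{sec:dense}
In this section we prove that $\Omega$ is dense. A Hitchin representation can be twisted along a simple closed curve in $n-1$ independent directions, whereas a measured lamination can be twisted in only one. We show that, for this reason, almost no twist has a lamination as its limit, unless some simple closed curve has length zero.

\subsection{Estimates for twist deformations}
Let $\fa=\{u\in\R^{n} : \sum u_{i}=0\}$, with the supremum norm, and let $\bar u=(-u_{n},\dots,-u_{1})$. Fix $\rho\in\Hit$ and an oriented simple closed geodesic $\beta$. An oriented geodesic $l$ of $\tilde S$, going from $l^{-}$ to $l^{+}$, determines the lines
\[
E_{i}(l)=\xi^{i}(l^{+})\cap\xi^{n-i+1}(l^{-}), \qquad 1\leq i\leq n \ .
\]
If $l$ is a lift of $\beta$, these are the eigenlines of the image of its stabiliser. Let $g_{u}(l)$ act on $E_{i}(l)$ by $e^{u_{i}}$.

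Fix a base point $o\in\tilde S$ outside the lifts of $\beta$. For $\gamma\in\Gamma$, let $l_{1},\dots,l_{m}$ be the lifts crossed by the segment from $o$ to $\gamma o$, in order, each oriented towards the left of the segment. Put $u^{j}=u$ if this orientation agrees with that of $\beta$, and $u^{j}=\bar u$ otherwise. The generalised twist of $\rho$ (\cite{Gol}) is the Hitchin representation
\[
\rho^{u}(\gamma)=g_{u^{1}}(l_{1})\cdots g_{u^{m}}(l_{m})\,\rho(\gamma) \ .
\]
Its conjugacy class does not depend on $o$. If $i(\gamma,\beta)=0$, then $\rho^{u}(\gamma)$ is conjugate to $\rho(\gamma)$.

The following estimates come from total positivity, in the spirit of \cite{FG}. See \cite{BL} and \cite{Gup} for related convexity properties of length functions.

\begin{prop}\label{prop:twist}
Let $\gamma$ be a closed geodesic crossing $\beta$ positively $m_{+}$ times and negatively $m_{-}$ times, with $m=m_{+}+m_{-}>0$. Let $u,u'\in\fa$ and $v=u-u'$.
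\begin{enumerate}
\item $|\omega_{k}^{\rho^{u}}(\gamma)-\omega_{k}^{\rho^{u'}}(\gamma)|\leq nm|v|$.
\item Up to an error bounded independently of $\rho$ and $u$, the function $u\mapsto\omega_{k}^{\rho^{u}}(\gamma)$ is a maximum of affine functions whose linear parts lie in a finite set independent of $\rho$.
\item $\ell_{\rho^{u}}(\gamma)+\ell_{\rho^{u'}}(\gamma)\geq|m_{+}v+m_{-}\bar v|$. The right-hand side is at least $|v+\bar v|/2$, and it is at least $|v|/2$ if $m_{+}\neq m_{-}$.
\end{enumerate}
\end{prop}
\begin{proof}
Take $o$ on the axis of $\gamma$ and put $l_{m+1}=\gamma l_{1}$. Let $P_{j}$ be a matrix whose $i$-th column spans $E_{i}(l_{j})$, with $P_{m+1}=\pm\rho(\gamma)P_{1}$. Then $\pm\rho^{u}(\gamma)$ is conjugate to
\[
M(u)=D_{1}A_{1}\cdots D_{m}A_{m}, \qquad A_{j}=P_{j}^{-1}P_{j+1}, \quad D_{j}=\mathrm{diag}(e^{u^{j}_{1}},\dots,e^{u^{j}_{n}}) \ .
\]
We claim that the $P_{j}$ can be chosen so that all minors of all the $A_{j}$ are positive. The geodesics $l_{j}$ are disjoint, have distinct endpoints and are coherently oriented. So, if $\rho$ is Fuchsian, we can take each $A_{j}$ to be the $(n-1)$-th symmetric power of a $2\times 2$ matrix with positive entries and determinant. Such a power is totally positive. In general, join $\rho$ to a Fuchsian representation and choose the $P_{j}$ continuously along the path. If two elements of $\Gamma$ have disjoint axes, any $n$ of their $2n$ eigenlines under a Hitchin representation are independent (\cite{BCL}). This says that no minor of $A_{j}$ vanishes along the path, and the claim follows.

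The entries of $\wedge^{k}M(u)$ are therefore sums of exponentials of linear forms in $u$, with positive coefficients. Replacing $u$ by $u'$ multiplies each entry by a factor between $e^{-km|v|}$ and $e^{km|v|}$. The spectral radius of a positive matrix is monotone in its entries, which gives (1). The trace of $\wedge^{k}M(u)$ is within a factor $2^{n}$ of its spectral radius, and the number of terms in this trace and their linear forms do not depend on $\rho$. This gives (2).

For (3), put $\sigma(u)=\sum_{j}u^{j}=m_{+}u+m_{-}\bar u$. The spectral radius of a positive matrix is at least each of its diagonal entries. So, for every $i$,
\[
\omega_{1}^{\rho^{u}}(\gamma)\geq\sigma_{i}(u)+\sum_{j}\log(A_{j})_{ii} \ .
\]
After conjugation by $\mathrm{diag}(1,-1,1,\dots)$, the matrices $A_{j}^{-1}$ have positive entries. The same argument applied to $M(u')^{-1}$ gives
\[
\omega_{1}^{\rho^{u'}}(\gamma^{-1})\geq-\sigma_{i}(u')+\sum_{j}\log(A_{j}^{-1})_{ii} \ .
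\]
By the Hadamard--Fischer inequality for totally positive matrices (\cite{Pin}), we have $(A_{j})_{ii}(A_{j}^{-1})_{ii}\geq 1$. Adding the two inequalities, we get $\ell_{\rho^{u}}(\gamma)+\ell_{\rho^{u'}}(\gamma)\geq\sigma_{i}(v)$. Exchanging $u$ and $u'$ gives the bound by $|\sigma(v)|$. The last assertions follow from
\[
\sigma(v)+\overline{\sigma(v)}=m(v+\bar v), \qquad \sigma(v)-\overline{\sigma(v)}=(m_{+}-m_{-})(v-\bar v) \ . \qedhere
\]
\end{proof}

\subsection{Density}
Let $L=\lim L_{\rho_{j}}/t_{j}$ be a limit length function. By Proposition \ref{prop:twist}(1) and the Arzel\`a--Ascoli theorem, along a subsequence the limits
\[
L^{u}=\lim_{j\to+\infty}\frac{1}{t_{j}}L_{\rho_{j}^{t_{j}u}}
\]
exist for all $u\in\fa$. They depend continuously on $u$, and $L^{0}=L$. Write $\nu^{u}=\nu_{L^{u}}$. By Proposition \ref{prop:twist}(2), each function $u\mapsto i(\nu^{u},\gamma)$ is piecewise affine. It is constant if $i(\gamma,\beta)=0$. The inequalities of Proposition \ref{prop:twist}(3) are homogeneous, so they hold for the $\nu^{u}$.

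\begin{prop}\label{prop:ae}
Let $n\geq 3$ and let $\beta$ be non-separating. For almost every $u\in\fa$:
\begin{enumerate}
\item $i(\nu^{u},\gamma)>0$ for every closed curve $\gamma$ with $i(\gamma,\beta)>0$;
\item $\nu^{u}$ is not an arational lamination.
\end{enumerate}
\end{prop}
\begin{proof}
(1) By Proposition \ref{prop:twist}(3), the set where $i(\nu^{u},\gamma)=0$ lies in a translate of the proper subspace $\{v : v+\bar v=0\}$. There are countably many $\gamma$.

(2) Let $U\subset\fa$ be the Borel set where $\nu^{u}$ is arational. We first show that $u\mapsto\nu^{u}$ is injective on $U$. Suppose that $\nu^{u}=\nu^{u'}$ is arational. By Lemma \ref{lm:currents}(2), for every $\epsilon>0$ there is a basis of $H_{1}(S,\Z)$ consisting of curves whose intersection with $\nu^{u}$ is less than $\epsilon$. Since $\beta$ is non-separating, one of them has $m_{+}\neq m_{-}$. Proposition \ref{prop:twist}(3) gives $|u-u'|\leq 4\epsilon$, so $u=u'$.

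Now complete $\beta=\alpha_{1}$ to a pants decomposition $\alpha_{1},\dots,\alpha_{3g-3}$. A measured lamination is determined by its Dehn--Thurston coordinates, namely its intersections with the $\alpha_{k}$ and a twist parameter for each $k$. There are curves $\alpha_{k}',\alpha_{k}''$, disjoint from the $\alpha_{j}$ with $j\neq k$, with the following property (\cite[Expos\'e 6]{FLP}, \cite{PH}). Once the intersections with all the $\alpha_{j}$ are fixed, the intersections with $\alpha_{k}'$ and $\alpha_{k}''$ are piecewise affine functions of the $k$-th twist parameter, and together they determine it.

All these curves except $\alpha'_{1}$ and $\alpha''_{1}$ have zero intersection with $\beta$. So the laminations $\nu^{u}$, for $u\in U$, differ only in their first twist parameter. It follows that the piecewise affine map
\[
\Phi:\fa\to\R^{2}, \qquad \Phi(u)=\big(i(\nu^{u},\alpha_{1}'),\,i(\nu^{u},\alpha_{1}'')\big)
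\]
is injective on $U$ and sends $U$ into a countable union of lines.

Consider a region on which $\Phi$ is affine. If $\Phi$ has rank $2$ there, the part of $U$ in this region lies in countably many hyperplanes. Otherwise, since $\dim\fa=n-1\geq 2$, the map $\Phi$ is constant along some direction. Then the part of $U$ in this region meets each line in that direction at most once, and it is null by Fubini's theorem. Hence $U$ has measure zero.
\end{proof}

\begin{teo}\label{thm:dense}
For $n\geq 3$ the set $\Omega$ is dense in $\partial\Hit$. In particular, $\Mod$ acts properly discontinuously on a dense open subset of $\partial\Hit$.
\end{teo}
\begin{proof}
Let $L_{0}$ be a non-zero limit length function, and recall the non-separating curves $\beta_{1},\dots,\beta_{d}$ that cut $S$ into discs. For $k=1,\dots,d$, apply the construction above to $L_{k-1}$ and $\beta=\beta_{k}$. Let $L_{k}=L_{k-1}^{u_{k}}$, where $u_{k}$ is small and satisfies the conclusions of Proposition \ref{prop:ae}. Each $L_{k}$ is a limit length function. By Proposition \ref{prop:twist}(1), $L_{d}$ can be made arbitrarily close to $L_{0}$, and in particular non-zero.

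Let $\gamma$ be a simple closed curve, and let $k$ be the largest index with $i(\gamma,\beta_{k})>0$. Then $i(\nu_{L_{k}},\gamma)>0$, and the later twists do not change this number. So $\nu_{L_{d}}$ has positive intersection with every simple closed curve. By the choice of $u_{d}$, it is not an arational lamination. By Theorem \ref{thm:BIPP} it is filling, that is, $[L_{d}]\in\Omega$. The set $\Omega$ is open and the action on it is properly discontinuous by \cite{BIPP}.
\end{proof}

\begin{oss}
The Hitchin components of $\mathrm{PSp}(2m,\R)$ and $\mathrm{PSO}(m,m+1)$, for $m\geq 2$, and of the split group $G_{2}$ are contained in $\Hit$ for $n=2m$, $2m+1$ and $7$ respectively. They are preserved by the twists with $u$ in their own Cartan subspace, which has dimension at least $2$ and on which $\bar u=u$. Replacing $\fa$ by this subspace in the proofs above, we see that Theorem \ref{thm:dense} holds for these groups as well.
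\end{oss}

\end{document}
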